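\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Hex}{\mathsf H}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Non-dense torus orbits]{Non-dense torus orbits beyond zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the quotient of $\SL_3(\R)$ by $\SL_3(\Z)$, or by a lattice coming from a cubic division algebra. Conjecturally, a proper compact subset of $X$ invariant under the diagonal group is a finite union of periodic orbits, and so is covered by $O(\delta^{-2})$ balls of radius $\delta$. Measure rigidity gives $O(\delta^{-2-\eps})$. We prove the bound $O(\delta^{-2}\exp((\log 1/\delta)^\eps))$ for every $\eps>0$.

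It follows that the periodic orbits of discriminant at most $D$ in such a set have total volume $O(\exp((\log D)^\eps))$, in place of $O(D^\eps)$. We obtain the same gain for the cubic fields in which Minkowski's bound is sharp up to a constant, and for the set of exceptions to Littlewood's conjecture. The proof combines an entropy inequality in the Heisenberg group with simplicial nonpositive curvature.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Orbits of the diagonal torus}
Let $G=\SL_3(\R)\cong\operatorname{PGL}_3(\R)$ and let $A$ be its group of positive diagonal matrices. We consider $X=\Gamma\backslash G$, where $\Gamma=\cO\cap G$ and $\cO\subset M_3(\R)$ is one of the following rings:
\begin{enumerate}
\item[(L-1)] $\cO=M_3(\Z)$, so that $X$ is the space of unimodular lattices;
\item[(L-2)] an order in a central division algebra of degree $3$ over $\Q$, so that $X$ is compact.
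\end{enumerate}
Periodic $A$-orbits on $X$ come from orders in totally real cubic fields. Each has a \emph{discriminant} and a \emph{volume}, proportional to the discriminant and the regulator of the order \cite[\S4.1]{ELMV1}.

\subsection{Conjectures and earlier work}
Conjectures of Cassels and Swinnerton-Dyer \cite{CSD} and Margulis \cite{Mar} predict that a compact $A$-invariant set $Y\ne X$ is a finite union of periodic orbits. In case (L-1) this would imply Littlewood's conjecture.

The main evidence is the classification of invariant measures of positive entropy by Einsiedler, Katok and Lindenstrauss \cite{EKL}, extended to (L-2) in \cite{ELMV1}. It shows that $Y$ has zero topological entropy. Equivalently, $Y$ is covered by $O(\delta^{-2-\eps})$ balls of radius $\delta$, where the factor $\delta^{-2}$ accounts for the directions along $A$. Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV1} deduced from the classification that the periodic orbits of discriminant at most $D$ in $Y$ have total volume $O(D^\eps)$.

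Much more is known for full \emph{packets} of periodic orbits, which have volume $D^{1/2+o(1)}$; see \cite{ELMV3,Kh,OAI}. But one orbit can have volume as small as $(\log D)^2$, and positive entropy is out of reach once the volume is $D^{o(1)}$. In other directions, the entropy theorem for $\times2,\times3$ is made effective in \cite{BLMV}, and Usuki \cite{Us} counts solutions of Littlewood's inequality outside sets of small dimension. Badziahin, Pavlenkov and Zorin \cite{BPZ} bound from below, on a logarithmic scale, any nonempty exceptional set for the $p$-adic Littlewood conjecture.

\subsection{Statement of results}
For $z$ in the plane $\mathfrak a=\{z\in\R^3:\sum z_i=0\}$ put $h_z=\operatorname{diag}(2^{z_1},2^{z_2},2^{z_3})$. Let $\Hex$ be the hexagon $\{z:|z_i-z_j|\le1\text{ for all }i,j\}$. For $\Omega\subset X$ set
\[
\Omega_R=\{x\in X: xh_z\in\Omega\text{ for all }z\in R\Hex\},\qquad \Omega_\infty=\bigcap_R\Omega_R .
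\]

\begin{Theorem}\label{main}
Let $\Omega\ne X$ be a compact subset of $X$ and let $\eps>0$. For $R\ge1$, the set $\Omega_{2R}$ is covered by $O_{\Omega,\eps}(2^{2R}\exp(R^\eps))$ balls of radius $2^{-R}$.

In particular, for $\delta\le 1/2$, a compact $A$-invariant set $Y\neq X$ is covered by
\[
O_{Y,\eps}\bigl(\delta^{-2}\exp((\log1/\delta)^\eps)\bigr)
\]
balls of radius $\delta$.
\end{Theorem}

Zero entropy is the same assertion with $\exp(o(R))$ in place of $\exp(R^\eps)$. We give three consequences. For $n=3$, the first strengthens Theorems 1.4 and 1.6 of \cite{ELMV1}.

\begin{Theorem}\label{periodic}
Let $\Omega\ne X$ be compact and let $\eps>0$. The periodic orbits of discriminant at most $D$ contained in $\Omega$ have total volume $O_{\Omega,\eps}(\exp((\log D)^\eps))$.
\end{Theorem}

Thus a sequence of distinct periodic orbits whose volumes are at least $\exp((\log\disc)^\eps)$ is unbounded in case (L-1), and becomes dense in case (L-2).

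For a totally real cubic field $K$ with regulator $R_K$, let $h_c(K)$ count the ideal classes that contain no integral ideal of norm less than $c\sqrt{\disc K}$. Conjecture 6.2 of \cite{ELMV1} asserts that $h_c(K)=0$ for all but finitely many $K$. Theorem 6.3 there bounds the following sum by $O(D^\eps)$.

\begin{Theorem}\label{minkowski}
For all $c,\eps>0$,
\[
\sum_{\disc K\le D}R_K\,h_c(K)\ll_{c,\eps}\exp((\log D)^\eps).
\]
In particular, among totally real cubic fields with $R_K\ge\exp((\log\disc K)^\eps)$, every ideal class contains an integral ideal of norm $o(\sqrt{\disc K})$.
\end{Theorem}

Write $\langle x\rangle$ for the distance from a real number $x$ to $\Z$.

\begin{Theorem}\label{littlewood}
For $c,\eps>0$ and $\delta\le1/2$, the set
\[
\{(\alpha,\beta)\in[0,1]^2: q\langle q\alpha\rangle\langle q\beta\rangle\ge c\text{ for all }q\ge1\}
\]
is covered by $O_{c,\eps}(\exp((\log1/\delta)^\eps))$ squares of side $\delta$. Hence the exceptions to Littlewood's conjecture have Hausdorff measure zero for each of the gauge functions $\exp(-(\log1/\delta)^\eps)$.
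\end{Theorem}

We do not prove the conjectures themselves. Our constants are ineffective, and the geometric part of the argument is specific to rank two.

\subsection{Outline of the proof}
Suppose that Theorem \ref{main} fails. For a polygon $P\subset\Hex$, consider the entropy of the piece $\{xh_{Rz}:z\in P\}$ of a suitable random orbit. We normalize by the entropy for $P=\Hex$, rather than by $R$. In the limit we obtain a nonzero, submodular, H\"older continuous function $f(P)$ (\S\ref{sec:rank}). Call $P$ \emph{closed} if enlarging it always increases $f$.

In \S\ref{sec:cross} we show that sides of closed polygons cannot cross if the sum of the corresponding roots is a root. The model is the commutator argument of Einsiedler and Katok \cite{EK}. In zero entropy the leafwise measures used there are trivial, and we replace them by an inequality between mutual informations.

In \S\ref{sec:curv} we deduce that a cover by closed polygons has a nonpositively curved nerve, in the sense of Januszkiewicz and \'Swi\k{a}tkowski \cite{JS}. This forces certain chains of polygons to double in length each time they pass a closed side. H\"older continuity permits only polynomial growth, so $f$ must vanish along such sides. A Diophantine lemma, which excludes rank one behaviour, then gives a contradiction.

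\section{Pieces of orbits}\label{sec:pieces}

In this section we encode finite pieces of orbits and record the two properties of $\Gamma$ that we need.

\subsection{Notation}
Fix a compact set $\Omega\ne X$. Implied constants may depend on $\Gamma$, $\Omega$ and $\eps$. From now on logarithms are to base $2$, and $\|g\|$ is the largest absolute value of an entry of $g$. The metric on $X$ comes from a left invariant Riemannian metric on $G$.

The roots are $\alpha_{ij}(z)=z_j-z_i$, and $u_{ij}(\tau)=1+\tau E_{ij}$. We write $g^z=h_z^{-1}gh_z$, so that $(g^z)_{ij}=2^{\alpha_{ij}(z)}g_{ij}$. Every statement below remains true, with the same proof, after a permutation of the indices $1,2,3$.

A \emph{polygon} is a nonempty set of the form $\{z\in\mathfrak a:\alpha_{ij}(z)\le c_{ij}\text{ for }i\neq j\}$. It may be a segment or a point. Its \emph{support numbers} $w_{ij}(P)=\max_P\alpha_{ij}$ satisfy
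\begin{equation}\label{tight}
w_{ij}+w_{ji}\ge0,\qquad w_{ik}\le w_{ij}+w_{jk}.
\end{equation}
Conversely, suppose that $w$ satisfies \eqref{tight}, with $w_{ii}=0$. Let $z^i$ be the orthogonal projection of $(w_{i1},w_{i2},w_{i3})$ to $\mathfrak a$. Then $\alpha_{jk}(z^i)\le w_{jk}$, with equality for $j=i$. So $w$ is the system of support numbers of a polygon, and this is the smallest polygon containing $z^1,z^2,z^3$.

We write $[E]$ for the smallest polygon containing a bounded set $E$, and put $P\vee P'=[P\cup P']$. The support numbers of $P\vee P'$ are the maxima of those of $P$ and $P'$.

\subsection{Codes}
Fix a small $\kappa>0$ such that $g\mapsto xg$ is injective on $\{\|g-1\|\le10\kappa\}$ for every $x\in\Omega$. Partition $\Omega$ into finitely many pieces, and choose a bounded lift $x\mapsto\tilde x\in G$, so that $\|\tilde x^{-1}\tilde x'-1\|\le\kappa$ whenever $x,x'$ lie in one piece.

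Suppose that $xh_z\in\Omega$ for all $z\in P$, and let $g_i$ be the lift of $xh_{z^i}$. The \emph{code} $\xi_P(x)$ consists of the three pieces containing the points $xh_{z^i}$, together with the elements $\gamma_i=g_1h_{z^i-z^1}g_i^{-1}$ of $\Gamma$.

We say that one function \emph{nearly determines} another if each value of the first occurs together with only $O(1)$ values of the second. Two functions are \emph{equivalent} if each nearly determines the other.

\begin{Lemma}\label{codes}
\begin{enumerate}
\item If $\xi_P(x)=\xi_P(x')$, then $x'=xg$ with $\|g^z-1\|\le\kappa$ for all $z\in P$.
\item If $x'=xg$ with $\|g^z\|\le C$ for all $z\in P$, then $\xi_P(x)$ leaves $O_C(1)$ possibilities for $\xi_P(x')$.
\item If $Q\subset P$, then $\xi_P$ nearly determines $\xi_Q$. If $P\cap P'\neq\emptyset$, then $(\xi_P,\xi_{P'})$ nearly determines $\xi_{P\vee P'}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
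(1) Equality of the $\gamma_i$ says that $g_i^{-1}g_i'=g^{z^i}$ for a single $g$, and then $x'=xg$. The bound holds at the three points $z^i$. Looking at each matrix entry, it holds on $P$.

(2) We have $g_i'=\beta_ig_ig^{z^i}$ with $\beta_i$ in a finite subset of $\Gamma$. Therefore $\gamma_i'=\beta_1\gamma_i\beta_i^{-1}$.

(3) Combine (1) and (2). For the second assertion, the elements $g$ supplied by $P$ and by $P'$ coincide, by injectivity at a point of $P\cap P'$.
\end{proof}

Let $p(R)$ be the logarithm of the number of values of $\xi_{R\Hex}$ on $\Omega_{2R}$, or $0$ if this set is empty. As $\|\gamma_i\|\le2^{O(R)}$, we have $p(R)\ll R$ for $R\ge1$. By Lemma \ref{codes}(1), the points with a given code are covered by $O(2^{2R})$ balls of radius $2^{-R}$. So Theorem \ref{main} will follow once we show that, for every $\eps\in(0,1)$,
\begin{equation}\label{goal}
p(R)\ll R^\eps\qquad(R\ge1).
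\end{equation}

\subsection{Unipotent segments}

\begin{Lemma}\label{nosegment}
There are $\eta,R_0>0$ such that no segment $\{yu_{13}(\tau):0\le\tau\le1\}$ lies in the $\eta$-neighbourhood of $\Omega_{R_0}$.
\end{Lemma}

\begin{proof}
Otherwise, by compactness, $\Omega_\infty$ contains such a segment. Expand it about its midpoint by elements of $A$ and take a limit. This shows that the compact set $Y=\{y:yU\subset\Omega_\infty\}$ is nonempty, where $U=u_{13}(\R)$.

In case (L-1), every $U$-orbit contains a lattice with a nonzero vector whose third coordinate vanishes. Its $A$-orbit is unbounded, a contradiction.

In case (L-2), the solvable group $AU$ preserves a probability measure on $Y$. Being $U$-invariant, this measure has positive entropy for some element of $A$. Average it over the four diagonal sign matrices in $G$. By \cite[Theorem 4.9 and the remark after Theorem 4.8]{ELMV1}, the only ergodic measure of positive entropy for the full diagonal group is Haar measure, since $3$ is prime. So $Y$ has positive Haar measure. By ergodicity of $A$ we get $Y=X$, a contradiction.
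\end{proof}

\subsection{A Diophantine lemma}
For $y=\Gamma g$ put $\cO_y=g^{-1}\cO g$. The stabilizer of $y$ is $\Gamma_y=\cO_y\cap G$. The next lemma plays the role of the exclusion of exceptional returns in \cite{EKL}. The device of forcing integral elements to commute is familiar from \cite{BL}.

\begin{Lemma}\label{dioph}
There are constants $C,Q_0$ with the following property. If $y\in\Omega_R$ and $Q_0\le Q\le2^{R/C}$, then
\[
\Sigma=\{\gamma\in\Gamma_y:\ \|\gamma\|\le Q,\ |\gamma_{13}|,|\gamma_{23}|\le Q^{-C}\}
\]
has $O((\log Q)^2)$ elements.
\end{Lemma}

\begin{proof}
Let $e_3$ be the third standard column vector. We first show that, for large $T\le2^{R/4}$,
\begin{equation}\label{column}
\beta\in\cO_y,\quad 0<\|\beta\|\le T\quad\Longrightarrow\quad\|\beta e_3\|\ge T^{-3}.
\end{equation}
In case (L-2) this follows from $|\det\beta|\ge1$. In case (L-1), the lattice $y$ has a bounded basis of row vectors, and one of them has a nonzero image $v$ under $\beta$. Then $v$ is a lattice vector with $\|v\|\ll T$ and $|v_3|\ll\|\beta e_3\|$. The element $\operatorname{diag}(T^{-4/3},T^{-4/3},T^{8/3})$ maps $y$ into $\Omega$. Hence $T^{8/3}|v_3|\gg1$, and \eqref{column} follows.

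Below, the exponents $O(1)$ are absolute, and $C$ is large compared with them. For $\gamma,\gamma'\in\Sigma$, the third column of $\gamma\gamma'-\gamma'\gamma$ has size at most $Q^{O(1)-C}$. By \eqref{column}, $\gamma$ and $\gamma'$ commute.

Let $m\in\Z[x]$ be the minimal polynomial of $\gamma\in\Sigma$. Applying $m(\gamma)=0$ to $e_3$ gives $|m(\gamma_{33})|\le Q^{O(1)-C}$. Suppose that $m=m_1m_2$ with monic integral factors of smaller degree. Their coefficients are at most $Q^{O(1)}$, and one of them satisfies $\|m_i(\gamma)e_3\|\le Q^{O(1)-C/2}$. Then $m_i(\gamma)=0$ by \eqref{column}, which is absurd. So $m$ is irreducible. The characteristic polynomial is a power of $m$, so either $\gamma=1$ or $\Q(\gamma)$ is a cubic field.

Such a field is its own centralizer in $\cO_y\otimes\Q$. Thus, if $\Sigma\ne\{1\}$, it consists of units of one cubic field, with all conjugates at most $3Q$ in absolute value. The logarithmic unit lattice has rank at most two, and its nonzero vectors have length bounded below by an absolute constant. The bound follows.
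\end{proof}

\section{The entropy of a polygon}\label{sec:rank}

From here to the end of \S\ref{sec:curv} we assume that \eqref{goal} fails for some $\eps\in(0,1)$. In this section we extract a limit object from that assumption.

Take near-maxima of $p(R)/R^\eps$ on longer and longer intervals $[1,R_1]$. This gives a sequence $R\to\infty$ along which
\begin{equation}\label{peak}
p(R)\ge R^\eps,\qquad p(R')\le2(R'/R)^\eps p(R)\quad(1\le R'\le R).
\end{equation}
Henceforth $R$ is a large member of this sequence. We put $p=p(R)$ and $\ell=R^{-\eps/20}$. A \emph{grid polygon} is a polygon in $\Hex$ whose support numbers lie in $\ell\Z$. There are $O(\ell^{-6})$ of them.

\subsection{A regular random point}
Choose one point of $\Omega_{2R}$ for each value of $\xi_{R\Hex}$. For such a point $x$ and a grid polygon $P$, let $k_P(x)$ be the integer part of $-\log$ of the proportion of chosen points that share the code $\xi_{RP}(x)$. We have $0\le k_P(x)\le p\ll R$. So all the $k_P$ are constant on some subset of proportion $2^{-O(\ell^{-6}\log R)}$.

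Let $x$ be uniformly distributed on this subset. With $H$ denoting Shannon entropy, define
\[
f_R(P)=H(\xi_{RP}(x))/p
\]
for every polygon $P\subset\Hex$. Then $f_R(\Hex)\to1$.

For a grid polygon, $\xi_{RP}(x)$ takes at most $2^{k_P+1}$ values, each with probability at most $2^{-k_P+O(\ell^{-6}\log R)}$. Hence, for some $E=O(R^{\eps/3})$,
\begin{equation}\label{regular}
\begin{gathered}
\xi_{RP}(x)\text{ takes at most }2^{pf_R(P)+E}\text{ values,}\\
\text{each with probability at most }2^{-pf_R(P)+E}.
\end{gathered}
\end{equation}

\subsection{Passing to the limit}

\begin{Proposition}\label{rank}
Along a subsequence, $f_R$ converges uniformly to a function $f\ge0$ on polygons in $\Hex$, with $f(\Hex)=1$ and the following properties:
\begin{enumerate}
\item[(F1)] $f(Q)\le f(P)$ if $Q\subset P$;
\item[(F2)] $f(P\vee P')+f(Q)\le f(P)+f(P')$ for any polygon $Q\subset P\cap P'$;
\item[(F3)] $f(P)\ll(\operatorname{diam}P)^\eps$, and $|f(P)-f(P')|\ll\max_{i,j}|w_{ij}(P)-w_{ij}(P')|^\eps$.
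\end{enumerate}
Each $f_R$ satisfies \textup{(F1)--(F3)} up to an additive error $O(1/p)$.
\end{Proposition}

\begin{proof}
We check the last assertion. Lemma \ref{codes}(3) and the submodularity of entropy give (F1) and (F2).

Suppose that $P\subset z+t\Hex$ with $z\in P$ and $1/R\le t\le1/2$. Then $xh_{Rz}\in\Omega_{2tR}$, so
\[
H(\xi_{RP})\le p(tR)+O(1)\le2t^\eps p+O(1)
\]
by \eqref{peak}. This gives the first part of (F3), since other values of $t$ follow from monotonicity.

For the second part, let $z^i$ and $z'^i$ be the three points attached to $P$ and $P'$. Then $P'$ lies in the join of $P$ with the three small polygons $[\{z^i,z'^i\}]$. Apply (F1), (F2) and the first part.

The polygons in $\Hex$ form a compact space, so the Arzel\`a--Ascoli argument provides the limit.
\end{proof}

In particular $f(P\vee P')\le f(P)+f(P')$ whenever $P$ meets $P'$. Lemma \ref{dioph} gives a similar inequality for certain \emph{disjoint} segments. Let $\omega=\frac13(-1,-1,2)$, so that $\alpha_{12}(\omega)=0$ and $\alpha_{13}(\omega)=\alpha_{23}(\omega)=1$.

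\begin{Proposition}\label{parallel}
There is $C_0$ with the following property. Let $z_0,z_1$ be at distance $d>0$, and suppose that the segments $\sigma_i=z_i+[0,C_0d]\,\omega$ lie in $\Hex$. Then
\[
f([\{z_0,z_1\}])\le f(\sigma_0)+f(\sigma_1).
\]
\end{Proposition}

\begin{proof}
Fix a point $x$, and let $x'$ have the same codes as $x$ on $R\sigma_0$ and $R\sigma_1$. Then $x'h_{Rz_i}=xh_{Rz_i}q_i'$, where $\|q_i'-1\|\le\kappa$ and the entries $(1,3)$, $(2,3)$ of $q_i'$ are at most $2^{-C_0dR}$.

With $h=h_{R(z_1-z_0)}$, the element
\[
\gamma(x')=hq_1'h^{-1}(q_0')^{-1}
\]
stabilizes $xh_{Rz_0}\in\Omega_R$. Its norm is $2^{O(dR)}$, and its entries $(1,3)$, $(2,3)$ are at most $2^{(O(1)-C_0)dR}$. Note that $d\le2/C_0$. For large $C_0$, Lemma \ref{dioph} therefore leaves $O(R^2)$ possibilities for $\gamma(x')$.

If $\gamma(x')=\gamma(x'')$, then $(q_0')^{-1}q_0''=h(q_1')^{-1}q_1''h^{-1}$. Hence $x''=x'g$ with $g^{Rz}$ bounded for $z=z_0,z_1$, and so for all $z\in P=[\{z_0,z_1\}]$. By Lemma \ref{codes}(2),
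\[
H(\xi_{RP}\mid\xi_{R\sigma_0},\xi_{R\sigma_1})\ll\log R=o(p).\qedhere
\]
\end{proof}

\section{Noncommuting roots}\label{sec:cross}

Choose any origin in $\mathfrak a$, and let $(a,b)$ be the coordinates given by $\alpha_{12}$ and $\alpha_{23}$. Suppose that the triangle $\Delta=\{a\ge0,\ b\ge0,\ a+b\le d\}$ lies in $\Hex$, and put
\[
\Phi(\tau)=f(\Delta\cap\{a\le\tau\}),\qquad\Psi(\tau)=f(\Delta\cap\{b\le\tau\}).
\]
The aim of this section is the following dichotomy.

\begin{Proposition}\label{crossing}
Either $\Phi(d/4)=\Phi(0)$ or $\Psi(d/4)=\Psi(0)$.
\end{Proposition}

\subsection{An additive lemma}
A measure on a set with gaps at every scale cannot be almost invariant under many translations. The next lemma expresses this in terms of mutual information $I$. It is in the spirit of the entropy growth results of Hochman \cite{Ho}, but we need an error term much smaller than the number of scales.

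\begin{Lemma}\label{additive}
Let $\delta=2^{-n}$ with $n\ge2$, and let $r,r'$ be random variables in $\delta\Z\cap[-1,1]$. Let $\mathcal E$ be the set of values of $r$. Suppose that, for every $B\ge\delta$, all components of $\mathcal E+[-B,B]$ have length at most $MB$. Then $y=r-r'$ satisfies
\[
H(y)\ll M^2(\log n)\bigl(I(r;y)+I(r';y)\bigr)+1.
\]
\end{Lemma}

\begin{proof}
We reveal $y$ by a sequence of binary questions. Condition on the answers so far. Let $J$ be the convex hull of the remaining values of $y$, and suppose that its length $B$ is positive.

If the conditional mean of $y$ is in the left half of $J$, ask whether $y$ is in the rightmost quarter. Otherwise ask whether it is in the leftmost quarter. Call the answer $\chi$, and let $\pi,1-\pi$ be the probabilities of its two values. The means of $y$ given these two values differ by at least $B/4$. Each question shrinks $J$ by a factor $3/4$ or better, so $O(n)$ questions determine $y$.

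On $\mathcal E+[-B,B]$, let $\phi$ be the distance to the left endpoint of the component, so that $0\le\phi\le MB$. Fix $y_0\in J$. The points $r$ and $r'+y_0$ lie in the same component, and so
\[
y-y_0=\phi(r)-\phi(r'+y_0).
\]
It follows that, for one of $r$ and $r'$, the two laws given $\chi$ are at total variation distance at least $1/(8M)$. Pinsker's inequality gives
\[
I(r;\chi)+I(r';\chi)\gg M^{-2}\pi(1-\pi).
\]
On the other hand, $H(\chi)\ll\pi(1-\pi)\log n+1/n$. Now average over the earlier answers and sum over the questions, using the chain rule.
\end{proof}

\subsection{An inequality at a corner}
Assume for now that the origin is a grid point. Put $\Pi(a,b)=[0,a]\times[0,b]$, and let $\Pi(a,b;c)$ be the part of it where the sum of the coordinates is at most $c$. Define
\begin{align*}
S_e(a,b)&=f_R(\Pi(a+e,b;a+b))-f_R(\Pi(a,b)),\\
T_e(a,b)&=f_R(\Pi(a,b+e;a+b))-f_R(\Pi(a,b)).
\end{align*}
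These are the entropies gained by pushing out a single side of the parallelogram.

\begin{Lemma}\label{corner}
Let $a,b\in\ell\Z$ satisfy $a,b\ge3\ell$ and $\Pi(a+2\ell,b+2\ell)\subset\Hex$. If $T_\ell(a+2\ell,b)\ge\ell^2$, then
\begin{multline*}
S_\ell(a,b)\le C_1\log R\,\bigl(S_{2\ell}(a,b)-S_{2\ell}(a,b+2\ell)\\
+T_{2\ell}(a,b)-T_{2\ell}(a+2\ell,b)+C_1/p\bigr),
\end{multline*}
where $C_1$ is independent of $R,a,b$.
\end{Lemma}

\begin{proof}
\emph{Step 1: coordinates.} Let $\xi=\xi_{R\Pi(a,b)}$, and let $z_0$ be the corner $(a,b)$. Choose a base point $x_0$ for each value of $\xi$. By Lemma \ref{codes}(1), every $x$ with that code satisfies
\[
xh_{Rz_0}=x_0h_{Rz_0}\,nm,\qquad n=\begin{pmatrix}1&s&r\\&1&t\\&&1\end{pmatrix},
\]
with $m$ lower triangular and $n,m$ within $O(\kappa)$ of the identity.

This factorization commutes with conjugation by $A$. So $m^{R(z-z_0)}$ is bounded when $z$ is the origin, and hence for all $z$ in the positive quadrant. For two points $x_1,x_2$ with the same $\xi$, the relative position is $m_1^{-1}(n_1^{-1}n_2)m_2$. The entries of $n_1^{-1}n_2$ in positions $(1,2)$, $(2,3)$, $(1,3)$ are
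\begin{equation}\label{heis}
s_2-s_1,\qquad t_2-t_1,\qquad r_2-r_1-s_1(t_2-t_1).
\end{equation}

Put $\delta=2^{-2\ell R}$. From now on $s,t,r$ are rounded to $\delta\Z$. Let $v$ be $r-st$ rounded to $\delta\Z$, and let $s^\flat,t^\flat$ be $s,t$ rounded to $\sqrt\delta\,\Z$. By \eqref{heis} and Lemma \ref{codes}, the variables on the left of the following table, taken together with $\xi$, are equivalent to $\xi_{RP}$ for the polygon $P$ on the right.
\[
\begin{array}{c|l}
s^\flat&\Pi(a+\ell,b;a+b)\\
s&\Pi(a+2\ell,b;a+b)\\
t&\Pi(a,b+2\ell;a+b)\\
t,r&\Pi(a,b+2\ell)\\
s,v&\Pi(a+2\ell,b)\\
s,v,t^\flat&\Pi(a+2\ell,b+\ell;a+b+2\ell)\\
s,t,r&\Pi(a+2\ell,b+2\ell;a+b+2\ell)
\end{array}
\]
Therefore $H(s^\flat\mid\xi)=pS_\ell(a,b)+O(1)$, and
\begin{align*}
I_1&:=I(s;t,r\mid\xi)=p\bigl(S_{2\ell}(a,b)-S_{2\ell}(a,b+2\ell)\bigr)+O(1),\\
I_2&:=I(t;s,v\mid\xi)=p\bigl(T_{2\ell}(a,b)-T_{2\ell}(a+2\ell,b)\bigr)+O(1).
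\end{align*}
We must show that $H(s^\flat\mid\xi)\ll(I_1+I_2+1)\log R$.

\emph{Step 2: gaps.} We claim that, given $(\xi,t)$, the set $\mathcal E$ of values of $r$ satisfies the hypothesis of Lemma \ref{additive} for a large constant $M$.

Suppose that this fails for some $B\geq\delta$, and put $L=MB$. As $r=O(\kappa)$, we have $L\le1$. The set $\mathcal E$ is $O(B)$-dense in an interval $[r_1,r_1+L]$ with $r_1\in\mathcal E$. Let $n_1$ be the unipotent factor of a point giving $r_1$.

Choose $h\in A$ so that $g\mapsto h^{-1}gh$ multiplies the entries $(1,2)$, $(2,3)$, $(1,3)$ by $M^{-1/2}$, $M^{1/2}/L$, $1/L$ respectively. For a point with the given $(\xi,t)$ and with $r$ in our interval, \eqref{heis} gives
\[
h^{-1}n_1^{-1}nh=u_{13}\bigl((r-r_1)/L\bigr)+O(M^{-1/2}).
\]
Write $m=m^-m^0$ with $m^-$ unipotent and $m^0\in A$. Since $a,b\ge3\ell$, we have $h^{-1}m^-h=1+o(1)$ as $R\to\infty$. Moreover
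\[
x_0h_{Rz_0}nm^-h=xh_{Rz_0}h(m^0)^{-1}\in\Omega_{R/2}.
\]
So the unit $u_{13}$-segment starting at $x_0h_{Rz_0}n_1h$ lies within $O(M^{-1/2})+o(1)$ of $\Omega_{R/2}$. For large $M$ and $R$ this contradicts Lemma \ref{nosegment}.

\emph{Step 3: a second sample.} Let $(t',r')$ be a conditionally independent copy of $(t,r)$ given $Z=(\xi,s,v)$. Then
\begin{equation}\label{commutator}
y:=r-r'=s(t-t')+O(\delta).
\end{equation}
Since $v$ is a function of $(s,t,r)$, conditional independence gives $I(t';s,t,r\mid\xi)=I_2$. By the chain rule and symmetry,
\begin{equation}\label{info}
I(s;t,t',r\mid\xi)\le I_1+I_2,\qquad I(s;t,t',r'\mid\xi)\le I_1+I_2.
\end{equation}

The probability that $|t-t'|\le\sqrt\delta$ is at most a constant times the product of two quantities: the number of values of $Z$, and the largest probability of a value of $(Z,t^\flat)$. By the table and \eqref{regular}, it is
\begin{equation}\label{collision}
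\ll2^{2E-pT_\ell(a+2\ell,b)}\le2^{2E-p\ell^2}\ll1/R,
\end{equation}
because $p\ell^2\ge R^{9\eps/10}$.

\emph{Step 4: conclusion.} Put $W=(\xi,t,t')$. By \eqref{commutator}, $(W,s)$ nearly determines $y$. So \eqref{info} shows that $I(r;y\mid W)$ and $I(r';y\mid W)$ are at most $I_1+I_2+O(1)$. Applying Lemma \ref{additive} for each value of $W$, we obtain
\[
H(y\mid W)\ll(I_1+I_2+1)\log R.
\]
When $|t-t'|>\sqrt\delta$, the pair $(W,y)$ nearly determines $s^\flat$. In any case $s^\flat$ takes $2^{O(R)}$ values. By \eqref{collision} and \eqref{info},
\[
H(s^\flat\mid\xi)\le H(s^\flat\mid W)+I_1+I_2\le H(y\mid W)+I_1+I_2+O(1).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{crossing}}
Suppose that $\Phi$ and $\Psi$ both increase by more than $\mu>0$ on $[0,d/4]$. Move the sides of $\Delta$ inwards by $O(\ell)$ to make it a grid polygon, and define $\Phi_R,\Psi_R$ using $f_R$. For large $R$ these functions also increase by more than $\mu$ on $[0,d/4]$. By (F3), they change by $O(\ell^\eps)$ in a step of length $\ell$.

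For $a,b\in[3\ell,d/3]$, property (F2) gives
\begin{equation}\label{lower}
\begin{aligned}
S_\ell(a,b)&\ge\Phi_R(a+\ell)-\Phi_R(a)-O(1/p),\\
T_\ell(a,b)&\ge\Psi_R(b+\ell)-\Psi_R(b)-O(1/p).
\end{aligned}
\end{equation}
It also gives $S_{2\ell}(a,b')\le S_{2\ell}(a,b)+O(1/p)$ for $b'\ge b$.

Split $\ell\Z\cap[3\ell,d/4]$ into two progressions of step $2\ell$. On one of them, say $\mathcal A$, the increments $\Phi_R(a+\ell)-\Phi_R(a)$ add up to at least $\mu/3$.

Increments of $\Psi_R$ smaller than $2\ell^2$ contribute at most $O(\ell)$ in total. So $\Psi_R(b+\ell)-\Psi_R(b)\ge2\ell^2$ for $\gg\mu\ell^{-\eps}$ values $b\in\ell\Z\cap[3\ell,d/4]$. Among them choose a $2\ell$-separated set $\mathcal B$ of size $k=\lceil(\log R)^2\rceil$.

By \eqref{lower}, Lemma \ref{corner} applies at every point of $\mathcal A\times\mathcal B$. We sum its conclusion over this set. The left side is at least $k\mu/3-o(1)$. By monotonicity in $b$, the differences of $S_{2\ell}$ add up to at most
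\[
\sum_{a\in\mathcal A}S_{2\ell}(a,b_0)+o(1)
\le\sum_{a\in\mathcal A}\bigl(f_R(\Pi(a+2\ell,b_0))-f_R(\Pi(a,b_0))\bigr)+o(1)\le1+o(1),
\]
where $b_0=\min\mathcal B$. The differences of $T_{2\ell}$ telescope in $a$, and by (F3) they add up to $O(k\ell^\eps)=o(1)$. All the error terms together are $O(k/(\ell p))=o(1)$.

We conclude that $k\mu\ll\log R$, which is false for large $R$.\qed

\section{Nonpositive curvature and the proof of Theorem \ref{main}}\label{sec:curv}

We now show that no function $f$ satisfies the conclusions of Propositions \ref{rank}, \ref{parallel} and \ref{crossing}. The space $X$ plays no further part in this section.

\subsection{Closed polygons}
Some triangle in $\Hex$ has a larger value of $f$ than one of its sides. Indeed, otherwise (F2) would show that every triangle has the same value as its medial triangle. By iteration and (F3) this value would be $0$. Since $\Hex$ is the join of six triangles with a common vertex, we would get $f(\Hex)=0$.

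Fix such a triangle $\Theta$. After permuting the indices, we may assume that
\[
\Theta=\{\alpha_{12}\ge t_-,\ \alpha_{13}\le c,\ \alpha_{32}\le c'\}
\]
and that the side in question is its base $\{\alpha_{12}=t_-\}$. We call $\alpha_{12}$ the \emph{height}. The apex has height $t_+=c+c'$. For $t_-\le t\le t_+$ put
\[
\Theta_t=\Theta\cap\{\alpha_{12}\le t\},\qquad\sigma_t=\Theta\cap\{\alpha_{12}=t\},\qquad F(t)=f(\Theta_t).
\]
Then $F$ is continuous, nondecreasing and nonconstant. The polygon $\Theta_t$ has the same support numbers as $\Theta$, except for $w_{12}$. Hence (F1) and (F2) give
\begin{equation}\label{cost}
f(P)\ge F(t')-F(t)\quad\text{if }P\subset\Theta\text{ meets both }\sigma_t\text{ and }\sigma_{t'}.
\end{equation}

Call a polygon $P\subset\Theta$ \emph{closed} if $f(P')>f(P)$ for every polygon $P'$ with $P\subsetneq P'\subset\Theta$. For any polygon $Q\subset\Theta$, consider the polygons between $Q$ and $\Theta$ with the same value of $f$ as $Q$. They are stable under joins, by (F2), and under limits, by (F3). So there is a largest one, the \emph{closure} of $Q$, and it is closed.

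Let $\mathcal T$ be the set of $t<t_+$ such that $F(t')>F(t)$ for all $t'>t$. For $t\in\mathcal T$ the polygon $\Theta_t$ is closed. Every value in $[F(t_-),F(t_+))$ is attained by $F$ on $\mathcal T$.

\begin{Lemma}\label{compatible}
If two closed polygons $P,P'$ intersect, then for $\{i,j,k\}=\{1,2,3\}$,
\begin{equation}\label{nc}
\min\bigl(w_{ik}(P),w_{ik}(P')\bigr)\le w_{ij}(P)+w_{jk}(P').
\end{equation}
\end{Lemma}

\begin{proof}
The argument is the same for all permutations, so take $(i,j,k)=(1,2,3)$. Place the origin so that $w_{12}(P)=w_{23}(P')=0$, and suppose that the left side $d$ of \eqref{nc} is positive.

Since the polygons meet, $w_{32}(P)\ge0$ and $w_{21}(P')\ge0$. Using \eqref{tight}, we find that $P$ contains $\{0\}\times[0,d]$ and $P'$ contains $[0,d]\times\{0\}$, in the coordinates of \S\ref{sec:cross}. So $\Delta\subset\Theta$.

If $\Phi(d/4)=\Phi(0)$, then by (F2) we can join $\Delta\cap\{a\le d/4\}$ to $P$ without increasing $f$. This is impossible, as $P$ is closed. In the same way $\Psi(d/4)\neq\Psi(0)$. This contradicts Proposition \ref{crossing}.
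\end{proof}

Consider finitely many pairwise intersecting closed polygons. Each inequality in \eqref{tight} has only two terms on its larger side. So, by Lemma \ref{compatible}, the minima of their support numbers satisfy \eqref{tight}. We conclude that
\begin{equation}\label{helly}
\text{their intersection is nonempty, and its support numbers are these minima.}
\end{equation}

\subsection{The nerve of a cover}
A simplicial complex is \emph{flag} if every set of pairwise adjacent vertices spans a simplex. We use the following special case of the projection lemma for systolic complexes \cite[\S7]{JS}; see also \cite{Ch}.

\begin{Theorem}[Januszkiewicz--\'Swi\k{a}tkowski]\label{JS}
Let $\mathcal N$ be a finite, connected, simply connected flag complex with no induced cycle of length $4$ or $5$. Let $\mathcal S_k$ be the set of vertices at distance $k$ from a fixed vertex. For $k\ge1$, the neighbours in $\mathcal S_{k-1}$ of a vertex of $\mathcal S_k$ are pairwise adjacent, and any two adjacent vertices of $\mathcal S_k$ have a common neighbour in $\mathcal S_{k-1}$.
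\end{Theorem}

\begin{Lemma}\label{nerve}
The nerve of a finite cover of $\Theta$ by closed polygons satisfies the hypotheses of Theorem \ref{JS}.
\end{Lemma}

\begin{proof}
The nerve is contractible, by the nerve theorem for compact convex sets. It is flag by \eqref{helly}.

Let $P_1,\dots,P_k$ be an induced cycle with $k\ge4$. Choose points $z_i\in P_i\cap P_{i+1}$ minimizing the Euclidean length of the closed broken line $z_1\dots z_k$. Consecutive points are distinct, because $P_{i-1}\cap P_{i+1}=\emptyset$. We claim that the angle at each $z_i$ is at least $2\pi/3$. The turning angles of a closed broken line have absolute values adding up to at least $2\pi$, so the claim gives $k\ge6$.

Let $e,e'$ be the unit vectors from $z_i$ towards $z_{i-1}$ and $z_{i+1}$. They lie in the tangent cones $V,V'$ of $P_i,P_{i+1}$ at $z_i$. Suppose that the sector they span has angle less than $2\pi/3$. Moving $z_i$ into this sector shortens the broken line, so the sector contains no nonzero vector of $V\cap V'$.

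As we turn from $e$ to $e'$, we therefore leave $V$ at a ray $\rho$, and strictly later enter $V'$ at a ray $\rho'$. There is a root $\alpha$, maximized on $P_i$ at $z_i$, which vanishes on $\rho$ and is positive on $\rho'$. Likewise there is a root $\alpha'$, maximized on $P_{i+1}$ at $z_i$, which vanishes on $\rho'$ and is positive on $\rho$.

The angle between $\rho$ and $\rho'$ is a multiple of $\pi/3$, hence equals $\pi/3$. So these rays bound a Weyl chamber with simple roots $\alpha,\alpha'$, and $\alpha+\alpha'$ is a root positive on both rays. Its maxima on $P_i$ and on $P_{i+1}$ then both exceed $\alpha(z_i)+\alpha'(z_i)$. This contradicts \eqref{nc}.
\end{proof}

\subsection{Chains double in length}
A \emph{chain of length $n$} is a sequence $P_0,\dots,P_n$ of polygons in which consecutive terms intersect.

\begin{Lemma}\label{doubling}
Let $\mathcal P$ be a finite cover of $\Theta$ by closed polygons, and let $t\in\mathcal T$. Let $K,K'\in\mathcal P$ be disjoint polygons meeting $\sigma_t$. Suppose that they are joined by a chain in $\mathcal P$ of length $n$ whose inner terms miss $\Theta_t$. Then they are joined by a chain in $\mathcal P$ of length at most $n/2$, all of whose terms meet $\sigma_t$.
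\end{Lemma}

\begin{proof}
Adjoin $\Theta_t$ to the cover as a new vertex, and let $\mathcal S_k$ be the spheres about it in the nerve. The ends of the chain lie in $\mathcal S_1$. Its inner terms are at distance at least $2$ from the new vertex.

Suppose that the largest of these distances is $k\ge3$, and take a maximal run $P_i,\dots,P_j$ in $\mathcal S_k$. Replace it by $j-i$ vertices of $\mathcal S_{k-1}$, namely a common neighbour of each consecutive pair. By Theorem \ref{JS} the result is a shorter chain. Repeating this, we reach a chain
\[
K,B_1,\dots,B_m,K'\qquad\text{with }B_i\in\mathcal S_2\text{ and }1\le m\le n-1.
\]

For $B\in\mathcal S_2$, let $t_B=-w_{21}(B)>t$ be its least height, and call $B\cap\sigma_{t_B}$ its \emph{bottom}. We claim that every $Z\in\mathcal S_1$ which meets $B$ contains the bottom of $B$.

Indeed, \eqref{nc} for $\Theta_t$ and $Z$ gives $w_{13}(Z)\le t+w_{23}(Z)$. Then \eqref{nc} for $B$ and $Z$ gives
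\[
\min\bigl(w_{23}(B),w_{23}(Z)\bigr)\le w_{13}(Z)-t_B<w_{23}(Z).
\]
So on the bottom of $B$ we have $\alpha_{23}\le w_{13}(Z)-t_B$, and hence both $\alpha_{23}\le w_{23}(Z)$ and $\alpha_{13}\le w_{13}(Z)$. The inequalities for $\alpha_{31}$ and $\alpha_{32}$ follow in the same way from $w_{32}(Z)\le w_{31}(Z)+t$. Those for $\pm\alpha_{12}$ hold because $Z$ meets both $\Theta_t$ and $B$. This proves the claim.

Let $N(B)$ be the set of neighbours of $B$ in $\mathcal S_1$. It is nonempty. Its members intersect one another, and all of them meet $\sigma_t$. Suppose that $B,B'\in\mathcal S_2$ intersect and that $t_{B'}\ge t_B$. By \eqref{helly}, $B$ meets the bottom of $B'$. The claim then gives $N(B')\subset N(B)$.

Thus consecutive sets $N_i=N(B_i)$ are nested, one way or the other. In particular every member of $N_i$ meets every member of $N_{i+1}$, and $N_{i+1}\cap N_{i+2}\neq\emptyset$. Starting from $K\in N_1$, we can therefore pass in one step to a member of $N_3$, then to a member of $N_5$, and so on. From $N_{m-1}$ or $N_m$, one more step reaches $K'\in N_m$. The total number of steps is at most $(m+1)/2\le n/2$.
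\end{proof}

\begin{Proposition}\label{vanish}
For every $t\in\mathcal T$ we have $f(\sigma_t)=0$.
\end{Proposition}

\begin{proof}
Suppose that $f(\sigma_t)>0$. For $t'>t$, let $K,K'$ be the closures of the two lateral sides of the trapezoid $\Theta\cap\{t\le\alpha_{12}\le t'\}$. By (F3) we can fix $t'$ so close to $t$ that $f(K)+f(K')<f(\sigma_t)$. Since $\sigma_t\subset K\vee K'$, the polygons $K$ and $K'$ are disjoint.

Put $\mu=F(t')-F(t)>0$, and let $J$ be a large integer. For $0\le j<J$, choose $t_j\in\mathcal T\cap[t,t')$ with $F(t_j)=F(t)+j\mu/J$.

By (F3), we can subdivide $\Theta$ into $O((J/\mu)^{2/\eps})$ triangles, each with $f<\mu/J$. Let $\mathcal P$ consist of their closures, together with $K$ and $K'$. By \eqref{cost}, no member of $\mathcal P$ other than $K,K'$ meets two of the segments $\sigma_{t_j}$.

Let $n_j$ be the least length of a chain in $\mathcal P$ from $K$ to $K'$ whose terms all meet $\sigma_{t_j}$. As $\sigma_{t_j}$ is connected, $1\le n_j\le|\mathcal P|$. The inner terms of a shortest chain for $\sigma_{t_{j+1}}$ miss $\Theta_{t_j}$. So Lemma \ref{doubling} gives $n_{j+1}\ge2n_j$. Therefore
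\[
2^{J-1}\le|\mathcal P|\ll(J/\mu)^{2/\eps},
\]
which is false for large $J$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Fix $t_0\in\mathcal T$. Taking values of $F$ slightly above $F(t_0)$, we find points $t_1>t_0$ of $\mathcal T$ arbitrarily close to $t_0$. Let $z_i$ be the endpoint of $\sigma_{t_i}$ from which this segment runs in the direction $\omega$.

As $t_1\to t_0$, the distance between $z_0$ and $z_1$ tends to zero, while the lengths of the two segments stay bounded below. So Proposition \ref{parallel} applies when $t_1$ is close enough to $t_0$. Together with \eqref{cost} and Proposition \ref{vanish}, it gives
\[
0<F(t_1)-F(t_0)\le f([\{z_0,z_1\}])\le f(\sigma_{t_0})+f(\sigma_{t_1})=0.
\]
This contradiction proves \eqref{goal} for every $\eps\in(0,1)$, and with it the first assertion of Theorem \ref{main}. For the second, take $\Omega=Y$ and $R=\log(1/\delta)$.\qed

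\section{Periodic orbits and arithmetic applications}\label{sec:apps}

It remains to deduce the other theorems of the introduction. Since $\eps$ is arbitrary, constant factors in the exponent can always be absorbed.

\subsection{Periodic orbits in a fixed compact set}

\begin{proof}[Proof of Theorem \ref{periodic}]
We use the separation of periodic orbits \cite[Proposition 2.3]{ELMV1}. It concerns elements $g_1,g_2$ of a fixed compact subset of $G$ such that $\Gamma g_1$ and $\Gamma g_2$ have periodic orbits of discriminant at most $D$. It states that $d(g_1,g_2)\gg D^{-2}$ unless $g_1^{-1}g_2$ normalizes $A$.

Take $\delta=D^{-3}$ with $D$ large. A ball of radius $\delta$ then meets the orbits under consideration in a set of volume $O(\delta^2)$. All of these orbits lie in $\Omega_\infty$. By Theorem \ref{main}, this set is covered by $O(\delta^{-2}\exp((\log D)^\eps))$ such balls.
\end{proof}

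\subsection{Minkowski's bound}

\begin{proof}[Proof of Theorem \ref{minkowski}]
Let the ideal $J$ represent a class counted by $h_c(K)$, and embed $J^{-1}$ as a lattice in $\R^3$. Its covolume is $\sqrt{\disc K}/N(J)$. For nonzero $x\in J^{-1}$, the ideal $xJ$ is integral, so $|N(x)|\,N(J)\ge c\sqrt{\disc K}$.

After rescaling to covolume one, every nonzero lattice vector therefore satisfies $|v_1v_2v_3|\ge c$. By Mahler's criterion, the orbit of this lattice lies in a compact set depending only on $c$.

By \cite[Corollary 4.4]{ELMV1}, this orbit is periodic, with volume proportional to $R_K$ and discriminant proportional to $\disc K$. The same result shows that each orbit arises from at most three pairs $(K,[J])$. Now apply Theorem \ref{periodic}. The last assertion follows from the first, used with $\eps/2$.
\end{proof}

\subsection{Littlewood's conjecture}

\begin{proof}[Proof of Theorem \ref{littlewood}]
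We work in case (L-1), and may assume that $c<1$. Let $\Omega$ be the compact set of lattices with no nonzero vector of supremum norm less than $c^{1/3}$. For a pair $(\alpha,\beta)$ in the given set, the lattice $x=\Gamma u_{12}(\alpha)u_{13}(\beta)$ satisfies $xh_z\in\Omega$ whenever $z_2,z_3\ge0$.

Put $\zeta=\frac13(-2,1,1)\in\Hex$. Then $xh_{t\zeta}\in\Omega_{t/2}$ for $t>0$. So the code of $x$ on the hexagon $t\zeta+(t/4)\Hex$ takes at most $2^{p(t/4)}$ values.

Let $N\geq4$, and use the hexagons with $t=4(5/4)^j\le N$, $j\geq 0$. Consecutive ones intersect, and together they cover the segment from $4\zeta$ to $N\zeta$. By \eqref{goal}, the resulting sequence of codes takes $2^{O(N^\eps)}$ values.

Suppose that two pairs have the same sequence of codes, and lie in the same square of a fixed, sufficiently fine subdivision of $[0,1]^2$. The elements $g$ that Lemma \ref{codes}(1) supplies for the various hexagons all coincide. Injectivity at $4\zeta$ identifies them with $u_{12}(\alpha'-\alpha)u_{13}(\beta'-\beta)$. The bound at $N\zeta$ then gives $|\alpha-\alpha'|,|\beta-\beta'|\le2^{-N}$. This proves the covering estimate.

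Every exception to Littlewood's conjecture belongs, modulo $\Z^2$, to one of these sets with $1/c$ an integer. So the assertion about Hausdorff measure follows from the covering estimate, used with $\eps/2$.
\end{proof}

\end{document}
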